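# Classification of blowup solutions to the higher dimensional equivariant Yang–Mills heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $SO(d)$-equivariant Yang–Mills heat flow on $\mathbb R^d$. For $d\ge 11$, particular solutions are known to blow up by concentrating the ground state at the speeds $\lambda(t)\sim c(T-t)^{2\ell/\alpha}$, $\ell=1,2,\dots$ We prove that for every $d\ge10$ *all* finite time blowup solutions behave in this way, except that for $d=10$, $\ell=1$ the speed is $2(T-t)/|\log(T-t)|$. Each index $\ell$ is attained by smooth compactly supported data. The data of index $\ell$ form local $C^1$ manifolds of codimension $\ell-1$, and index $1$ is open and dense among the blowup data. For $5\le d\le 9$, every blowup is of type I. The main tool is a frequency function that is monotone along the nonlinear flow.

## 1. Introduction

The Yang–Mills heat flow deforms a connection along the negative gradient of the squared $L^2$ norm of its curvature. In the critical dimension $d=4$ it has no finite time singularities on compact manifolds [Wa]. For $d\ge5$ singularities do occur [Gr]. On the trivial $SO(d)$-bundle over $\mathbb R^d$, the flow preserves the connections $u(|x|,t)(\delta^i_\mu x^j-\delta^j_\mu x^i)\,dx^\mu$, for which it becomes
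$$\partial_tu=\partial_r^2u+\frac{d+1}{r}\partial_ru-3(d-2)u^2-(d-2)r^2u^3 .\tag{1.1}$$
We take initial data in
$$X=\{u_0:\ \|u_0\|_X=\|(1+r)u_0\|_{L^\infty(\mathbb R_+)}<\infty\}.$$
This loses no generality, since every smooth solution belongs to $X$ at positive times (Remark 11.1). Let $T=T(u_0)$ be the maximal existence time. A blowup is of *type I* if $(T-t)\|u(t)\|_{L^\infty}$ stays bounded, and of *type II* otherwise. Let $Q$ be the steady state with $Q(0)=-1$, $Q'(0)=0$, and for $d\ge10$ put
$$\alpha=\tfrac12\Big(d-4-\sqrt{d^2-12d+24}\Big)\in(1,2].$$

For $5\le d\le9$ there is an explicit self-similar blowup solution [We], and it is stable [DS, GS]. For $d\ge10$, Bizoń and Wasserman [BW] excluded smooth self-similar solutions and inferred that singularities must be of type II. For $d\ge11$, Yi [Y] and Bensouilah, Duong and Ghoul [BDG] constructed solutions concentrating $Q$ at the speeds $(T-t)^{2\ell/\alpha}$, with stability or finite codimensional stability near the constructed data. These works do not say whether other profiles or speeds are possible. They also leave out $d=10$, where Yi conjectures type II blowup with different rates [Y]. We settle both questions.

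**Theorem 1.1 (Classification of blowup solutions).** *Let $d\ge10$, $u_0\in X$ and $T=T(u_0)<\infty$. Then $\lambda(t)=-1/u(0,t)$ is positive for $t$ near $T$, and*
$$u(r,t)=\frac1{\lambda(t)}Q\Big(\frac r{\sqrt{\lambda(t)}}\Big)+\tilde u(r,t),\qquad \lambda(t)\|\tilde u(t)\|_{L^\infty(\mathbb R_+)}\to0\quad(t\to T).\tag{1.2}$$
*Moreover, there is a unique integer $\ell\ge1$, the index of the blowup, such that the following holds as $t\to T$ and as $r\to0$.*

*(i) If $(d,\ell)\ne(10,1)$, there are $c,c'>0$ with*
$$\lambda(t)\sim c\,(T-t)^{2\ell/\alpha},\qquad 1+r^2u(r,T)\sim(-1)^\ell c'\,r^{2\ell-\alpha}.$$

*(ii) If $(d,\ell)=(10,1)$, then*
$$\lambda(t)\sim\frac{2(T-t)}{|\log(T-t)|},\qquad 1+r^2u(r,T)\sim-\frac1{8|\log r|}.$$

Let $\Sigma_\ell\subset X$ be the set of data that blow up with index $\ell$. Thus $\Sigma=\bigcup_\ell\Sigma_\ell$ is the set of all blowup data.

**Theorem 1.2 (Existence of all blowup speeds).** *For every $d\ge10$ and $\ell\ge1$, the set $\Sigma_\ell$ contains a function in $C_0^\infty(\mathbb R_+)$.*

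**Theorem 1.3 (Stability and genericity).** *Let $d\ge10$.*

*(i) Let $u^*\in\Sigma_\ell$. There are a neighborhood $\mathcal O$ of $u^*$ in $X$ and $\theta_0>0$ such that*
$$\mathcal M=\{u_0\in\mathcal O\cap\Sigma_\ell:\ |T(u_0)-T(u^*)|<\theta_0\}$$
*is a $C^1$ submanifold of codimension exactly $\ell-1$, on which $T$ is $C^1$.*

*(ii) $\Sigma_1$ is open in $X$ and dense in $\Sigma$. In particular, $\Sigma\setminus\Sigma_1$ is nowhere dense in $X$.*

The range $d\ge10$ is optimal among supercritical dimensions.

**Theorem 1.4 (Lower dimensions).** *If $5\le d\le9$, every finite time blowup of (1.1) is of type I.*

**Remark 1.5 (Related results).** Quantized type II rates go back to Herrero and Velázquez [HV] for the semilinear heat equation. For the harmonic map flow they were constructed in [BS, GIN], and a logarithmic correction in the borderline dimension appears in [Bi]. For the radial supercritical heat equation, Matano [Ma] and Mizoguchi [Mi] classified the rates under additional assumptions on the data. Mizoguchi and Souplet [MiS] classified gradient blowup for the one-dimensional viscous Hamilton–Jacobi equation. These classifications rely on zero numbers and braid groups. For recent classifications in energy critical problems, see [JK].

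**Remark 1.6 (Method and scope).** The key observation is that, around the singular steady state $-r^{-2}$, the nonlinearity is purely absorbing, which makes the Dirichlet quotient monotone. Such quotients are classical [FS, P]. So are the Gaussian energy [GK] and the invariant cones [MS] used below. Lemma 4.2 extends the theorem of [BW] to singular profiles by differentiating the profile equation, as they do. Theorem 1.4 adapts an argument of Matano and Merle [MM]. We do not treat non-equivariant perturbations.

**Remark 1.7 (Structure of the paper).** Sections 2 and 3 introduce the variables and the strategy. Section 4 studies the self-similar flow. Section 5 proves Theorem 1.1 from three lemmas, which are established in Sections 6 and 11. Sections 7, 8 and 9 prove Theorems 1.2, 1.3 and 1.4. Section 10 concerns the ground state.

## 2. Mathematical setting

Put $k=d-2$. We regard $u$ as a radial function on $\mathbb R^{d+2}$, so that $u_t=\Delta u-3ku^2-kr^2u^3$. The nonlinearity is a continuous polynomial map of $X$ into itself. Standard semilinear theory therefore gives a maximal solution, smooth for $t>0$, with $\|u(t)\|_X\to\infty$ if $T(u_0)<\infty$. The flow preserves order and $T$ is lower semicontinuous. The map $(u_0,t)\mapsto(u(t),u_r(t))\in X^2$ is $C^1$ on $\{0<t<T(u_0)\}$.

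The function $w=1+r^2u$ solves
$$w_t=w_{rr}+\frac{d-3}{r}w_r+\frac k{r^2}(w-w^3),\qquad w(0,t)=1.\tag{2.1}$$
The next two lemmas are proved in Sections 11 and 10.

**Lemma 2.1 (A priori bounds).** *Let $d\ge5$, $0<t_1<T(u_0)$ and $B\ge\|u(t_1)\|_X$. For $t_1\le t<T(u_0)$,*
$$u\le B,\qquad |w|\le1+Br,\qquad |u|\le 2r^{-2}+Br^{-1}.\tag{2.2}$$

Hence a solution blows up exactly when it is unbounded below near $r=0$. It extends smoothly to $t=T$ for $r>0$.

**Lemma 2.2 (Ground state).** *For $d\ge5$, $Q$ is global and $W(\xi)=1+\xi^2Q(\xi)$ tends to $0$ at infinity. If $d\le9$, then $W$ changes sign infinitely often. If $d\ge10$, then $W>0$, $W'<0$, and $\xi^\alpha W$ increases to a limit $q_0\in(0,\infty)$. If $d=10$, then $W=(1+\xi^2)^{-1}$.*

From here through Section 8, $d\ge10$. Set
$$\beta=\frac\alpha2\in\Big(\frac12,1\Big],\qquad n=d-2-2\alpha\ge4,\qquad \Delta_n=\partial_r^2+\frac{n-1}r\partial_r .$$
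Since $\alpha^2-(d-4)\alpha+k=0$, the function $v=r^\alpha w$ solves
$$v_t=\Delta_nv-kr^{-2-2\alpha}v^3 .\tag{2.3}$$
Each of $v$, $v_t$ and the difference of two such solutions solves an equation $z_t=\Delta_nz-Uz$ with $U\ge0$. Each vanishes at $r=0$ and has polynomial growth. The maximum principle thus applies to (2.3), and it gives
$$|z(t)|\le e^{(t-t_0)\Delta_n}|z(t_0)|\qquad\text{for }z=v\text{ and }z=v_t.\tag{2.4}$$

Given $T$, we use the self-similar variables
$$y=\frac r{\sqrt{T-t}},\qquad\tau=-\log(T-t),\qquad\tilde w(y,\tau)=w(r,t),\qquad f=y^\alpha\tilde w=(T-t)^{-\beta}v .$$
Then
$$f_\tau+(A-\beta)f+U_ff=0,\qquad A=-\Delta_n+\frac y2\partial_y,\qquad U_f=ky^{-2-2\alpha}f^2=\frac{k\tilde w^2}{y^2}.\tag{2.5}$$
The rescaled time derivative is
$$F=(T-t)^{1-\beta}v_t=f_\tau+\frac y2f_y-\beta f=\Delta_nf-U_ff.\tag{2.6}$$

## 3. Strategy of the proof

Equation (2.5) is the gradient flow of a semiconvex energy. It therefore defines a global semiflow, even past singularities of $u$. Every trajectory converges to $0$ or to $\pm y^\alpha$, and at a blowup time the limit must be $0$.

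The monotone frequency then shows that $f\approx a(\tau)\phi_\ell$ for a single eigenfunction $\phi_\ell$ of $A$. In particular, faster than exponential decay is impossible.

Next, (2.4) shows that $F=O(|a|)$. On each time slice, (2.6) is therefore a small perturbation of the ground state ODE. This gives the inner profile and matches its scale with $a(\tau)$.

For Theorems 1.2 and 1.3 we apply degree theory to the global semiflow. We then check by comparison that $u$ has not blown up earlier.

## 4. Spectral analysis and the frequency

### 4.1. The limit operator

Let $\rho=y^{n-1}e^{-y^2/4}$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2_\rho$. We use the following standard facts.

The space $H^1_\rho$ embeds compactly in $L^2_\rho$ and in $C_{loc}(0,\infty)$. Since $n>2$, the space $C_0^\infty(0,\infty)$ is dense in $H^1_\rho$, and Hardy's inequality $\|f/y\|\le C\|f\|_{H^1_\rho}$ holds. The operator $A$, defined by the form $\|f_y\|^2$, has the orthogonal eigenbasis of Laguerre polynomials
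$$\phi_j(y)=\sum_{i=0}^j\binom ji\frac{(-y^2/4)^i}{(n/2)_i},\qquad A\phi_j=j\phi_j,\qquad \frac y2\phi_j'=j(\phi_j-\phi_{j-1}).\tag{4.1}$$
Here $(\cdot)_i$ is the rising factorial. Note that $\phi_j(0)=1$. We put $\hat\phi_j=\phi_j/\|\phi_j\|$.

### 4.2. The semiflow

Define
$$K=\{f\in H^1_\rho:\ |f|\le y^\alpha(1+y)\},\qquad P(f)=\langle U_ff,f\rangle,$$
$$E(f)=\frac12\|f_y\|^2-\frac\beta2\|f\|^2+\frac14P(f).$$
On $K$ we have $0\le U_f\le C(1+y^{-2})$. By Hardy's inequality, $P$ and $E$ are finite on $K$ and continuous there for the $H^1_\rho$ norm.

**Lemma 4.1.** *Equation (2.5) defines a semiflow $S(\tau)$, $\tau\ge0$, on $K$. It is jointly continuous for the $L^2_\rho$ norm. Along trajectories, $E$ is absolutely continuous and $E'=-\|f_\tau\|^2$.*

*Proof.* The functional $J=E+\frac\beta2\|\cdot\|^2$ is convex and lower semicontinuous on $L^2_\rho$. By [Br, Ch. III], the problem $f_\tau+\partial J(f)\ni\beta f$ with $J(f(0))<\infty$ has a unique global solution with $f_\tau\in L^2_{loc}([0,\infty);L^2_\rho)$. This solution satisfies the stated energy identity, and solutions depend continuously on the data.

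The function $\bar f=y^\alpha(1+y)$ is a supersolution of (2.5), by the computation in the proof of Lemma 2.1. Testing with $(\pm f-\bar f)_+$ shows that $K$ is invariant. By density, (2.5) then holds against all test functions in $H^1_\rho$. ∎

The difference $g=f_1-f_2$ of two trajectories $f_i=y^\alpha\tilde w_i$ satisfies
$$g_\tau+(A-\beta)g+Ug=0,\qquad U=ky^{-2}(\tilde w_1^2+\tilde w_1\tilde w_2+\tilde w_2^2)\ge0 .\tag{4.2}$$
By uniqueness, classical solutions give trajectories. Precisely, if $f_0=y^\alpha w(Ry,t_0)\in K$, then
$$S(\tau)f_0=y^\alpha w\big(Re^{-\tau/2}y,\ t_0+R^2(1-e^{-\tau})\big)\tag{4.3}$$
as long as the time on the right is less than $T(u_0)$.

**Lemma 4.2.** *Every trajectory converges to $0$, $y^\alpha$ or $-y^\alpha$, in $L^2_\rho$ and locally uniformly on $(0,\infty)$.*

*Proof.* The set $K$ is bounded in $L^2_\rho$ and $E$ decreases. So the trajectory is bounded in $H^1_\rho$, and $\int^\infty\|f_\tau\|^2<\infty$. Its $\omega$-limit set is therefore a nonempty connected set of equilibria in $K$.

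Let $f=y^\alpha\tilde w$ be such an equilibrium. Then
$$\tilde w''+\Big(\frac{d-3}y-\frac y2\Big)\tilde w'+\frac k{y^2}(\tilde w-\tilde w^3)=0,\qquad|\tilde w|\le1+y.$$
Interior estimates in the variable $\log y$ give $|y^j\tilde w^{(j)}|\le C_j$ on $(0,1]$. At infinity, $y^{d-3}e^{-y^2/4}\tilde w'$ has a limit, which must be zero by the bound on $\tilde w$. Integrating from infinity shows that the derivatives of $\tilde w$ grow at most polynomially.

Hence $F=\frac12y^{\alpha+1}\tilde w'$ belongs to $H^1_\rho$. Differentiating (2.3) in time gives $(A+1-\beta+3U_f)F=0$, and so
$$\|F_y\|^2+(1-\beta)\|F\|^2+3\langle U_fF,F\rangle=0.$$
As $\beta\le1$, $F$ is constant and $\tilde wF=0$. Thus $\tilde w$ is constant, equal to $0$ or $\pm1$. ∎

### 4.3. The frequency

For $f\ne0$ put
$$N=\frac{2E(f)}{\|f\|^2},\qquad\kappa=\frac{P(f)}{2\|f\|^2},\qquad\psi=\frac f{\|f\|}.$$
Then
$$N+\beta=\|\psi_y\|^2+\kappa,\qquad \frac d{d\tau}\log\|f\|=-(N+\kappa).\tag{4.4}$$
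Since $\|f_\tau\|^2/\|f\|^2=\|\psi_\tau\|^2+(N+\kappa)^2$, the energy identity yields
$$N'=-2\|\psi_\tau\|^2-2\kappa(N+\kappa).\tag{4.5}$$

**Lemma 4.3.** *Suppose $f(0)\neq0$ and $E(f(\sigma))\ge0$. On $[0,\sigma]$, $f$ is never zero, $N$ is nonnegative and nonincreasing, and*
$$N\le-\frac d{d\tau}\log\|f\|\le2N(0)+\beta .$$
*This holds for every $\sigma$ if $f(\tau)\to0$.*

*Proof.* We have $E\ge0$ on $[0,\sigma]$. As long as $f\ne0$, (4.5) gives $N'\le0$, and (4.4) gives $\kappa\le N+\beta$. The inequalities follow, and the upper one prevents $f$ from vanishing. If $f\to0$, then $E\ge\lim(-\frac\beta2\|f\|^2)=0$ at all times. ∎

**Lemma 4.4.** *Let $f_i$ be nonzero trajectories, each tending to $0$. Suppose $N_i(0)$ and $N_i(1)$ have the same finite limit $N_*$. Then $N_*=\ell-\beta$ for an integer $\ell\ge1$. The sequence $\psi_i(0)$ is bounded in $H^1_\rho$, and its only possible limit points are $\pm\hat\phi_\ell$.*

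*Proof.* The bound follows from (4.4). By (4.5), $\int_0^1(\|\partial_\tau\psi_i\|^2+\kappa_i^2)\,d\tau\to0$. Along a subsequence, therefore, $\psi_i(\tau)\to\psi_*$ in $L^2_\rho$ uniformly on $[0,1]$, where $\psi_*$ is independent of $\tau$ and $\|\psi_*\|=1$. We have
$$\frac d{d\tau}\langle\psi_i,\phi_j\rangle+(j-\beta-N_i-\kappa_i)\langle\psi_i,\phi_j\rangle=-\langle U_{f_i}\psi_i,\phi_j\rangle .$$
The right side is at most $(2\kappa_i)^{1/2}\langle U_{f_i}\phi_j,\phi_j\rangle^{1/2}\le C_j\kappa_i^{1/2}$ in absolute value. Integrating over $[0,1]$ gives $(j-\beta-N_*)\langle\psi_*,\phi_j\rangle=0$ for all $j$. Finally, $\ell\ge1$ because $N_*\ge0$. ∎

Apply this lemma to the time translates of one nonzero trajectory tending to $0$, and note that $\int^\infty\kappa^2<\infty$ by (4.5). We obtain an integer $\ell\ge1$, the **order** of the trajectory, such that
$$N(\tau)\downarrow\ell-\beta,\qquad\psi(\tau)\to\pm\hat\phi_\ell,\qquad\log\|f(\tau)\|=-(\ell-\beta+o(1))\tau .\tag{4.6}$$
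The convergence of $\psi$ holds in $L^2_\rho$ and locally uniformly on $(0,\infty)$. The sign is fixed by continuity.

### 4.4. Invariant cones

Fix $\ell\ge1$. Let $\Pi$ be the orthogonal projection onto $\operatorname{span}(\phi_0,\dots,\phi_{\ell-1})$. Write $g_+=\Pi g$, $g_-=g-g_+$ and $\nu=\ell-\beta-\frac12$.

**Lemma 4.5.** *There is $\epsilon_\ell\in(0,\|y^\alpha\|)$ with the following properties. Let $g=f_1-f_2$ be the difference of two trajectories.*

*(a) On any interval where $\|f_1\|,\|f_2\|\le\epsilon_\ell$, the quantity $e^{2\nu\tau}(\|g_+\|^2-\|g_-\|^2)$ is nondecreasing.*

*(b) If both trajectories have order at least $\ell$ and $\|f_i(0)\|\le\epsilon_\ell$, then for all $\tau\ge0$*
$$\|g_+(\tau)\|\le\|g_-(\tau)\|\le e^{-(\nu+1/4)\tau}\|g(0)\| .$$

*Proof.* The potential in (4.2) is at most $C(1+y^{-2})$, and it tends to $0$ in measure as $\|f_i\|\to0$. The range of $\Pi$ is a finite dimensional space of polynomials. Dominated convergence therefore gives $\langle Ug_+,g_+\rangle\le\frac12\|g_+\|^2$ if $\epsilon_\ell$ is small. The cross terms cancel in
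$$\langle Ug,g_+-g_-\rangle=\langle Ug_+,g_+\rangle-\langle Ug_-,g_-\rangle\le\tfrac12\|g_+\|^2 .$$
Hence
$$\tfrac12\big(\|g_+\|^2-\|g_-\|^2\big)'\ge-\nu\|g_+\|^2+(\nu+\tfrac12)\|g_-\|^2,$$
which proves (a).

In case (b), Lemma 4.3 gives $\|f_i(\tau)\|\le\epsilon_\ell e^{-(\nu+1/2)\tau}$. The quantity in (a) thus tends to $0$, so it is nonpositive. Also $-\langle Ug,g_-\rangle\le\frac14\langle Ug_+,g_+\rangle\le\frac18\|g_-\|^2$. Therefore $\frac12(\|g_-\|^2)'\le-(\nu+\frac14)\|g_-\|^2$. ∎

## 5. Proof of the classification without technical details

Let $T=T(u_0)<\infty$. By (2.2), $f(\tau)\in K$ for large $\tau$. By Lemma 4.2, $f(\tau)$ tends to some $f_\infty\in\{0,\pm y^\alpha\}$. We use three lemmas.

**Lemma 5.1 (Pointwise estimates).** *There is a function $\delta(\tau)\to0$ such that, for large $\tau$, $R=e^{-\tau/2}$, $T-2R^2\le t<T$ and $y>0$,*
$$|v_t(Ry,t)|\le\delta(\tau)R^{\alpha-2}e^{y^2/16}.$$
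*If $f_\infty=0$, then $\delta(\tau)\le C\|f(\tau)\|$ and $|v(Ry,t)|\le C\|f(\tau)\|R^\alpha e^{y^2/16}$.*

Define $\xi_0$ by $W(\xi_0)=\frac34$.

**Lemma 5.2 (Inner region).** *There are $\delta_0,C>0$ with the following property. Let $\tilde w\in C^2[0,1]$ with $\tilde w(0)=1$ and $|\tilde w|\le2$. Suppose $f=y^\alpha\tilde w$ satisfies $|\Delta_nf-U_ff|\le\delta\le\delta_0$ on $(0,1]$. Suppose $\tilde w$ takes the value $\frac34$, let $y_1$ be the first such point, and put $b=y_1/\xi_0$. Then*
$$|f(y)-y^\alpha W(y/b)|\le C\delta\max(y,y_1)^2\qquad(0<y\le1).$$

**Lemma 5.3 (Regularity criterion).** *Let $u$ be a smooth solution on $[0,R]\times[t_0,t_1)$, where $t_1\le t_0+R^2$. If $w\ge\frac34$ on $\{t=t_0\}$ and on $\{r=R\}$, then $-u\le\frac12(r^2+t-t_0)^{-1}$.*

### Proof of Theorem 1.1

By (2.6) and Lemma 5.1, Lemma 5.2 applies to $\tilde w(\cdot,\tau)$ for large $\tau$ whenever $y_1$ exists, with $\delta=2\delta(\tau)$.

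**Step 1: the limit is zero.** Suppose instead that $\tilde w(1,\tau)\to\pm1$. Whenever $y_1$ exists, Lemma 5.2 gives $-o(1)\le\tilde w(1,\tau)\le\frac34+o(1)$. So $y_1$ does not exist for large $\tau$. Thus $\tilde w>\frac34$ on $[0,1]$, and $\tilde w(1,\tau)\to1$.

With $R=e^{-\tau/2}$, Lemma 5.1 gives $|w(R,t)-\tilde w(1,\tau)|\le2\delta(\tau)$ for $T-R^2\le t<T$. Lemma 5.3 and (2.2) then show that $u$ is bounded up to time $T$. This is a contradiction.

Hence $f\to0$. The trajectory is nonzero since $\tilde w(0,\tau)=1$, so it has an order $\ell\ge1$. Put $a(\tau)=\langle f,\phi_\ell\rangle/\|\phi_\ell\|^2$. By (4.6) and Lemma 5.1,
$$f/a\to\phi_\ell\ \text{ locally uniformly on }(0,\infty),\qquad|f|+|F|\le C|a|e^{y^2/16}.\tag{5.1}$$

**Step 2: matching.** Now $\tilde w(1,\tau)\to0$, so $y_1(\tau)$ and $b(\tau)$ exist for large $\tau$, and
$$|f(y,\tau)-y^\alpha W(y/b)|\le C|a|\max(y,y_1)^2\qquad(0<y\le1).\tag{5.2}$$
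Taking $y=1$ gives $W(1/b)\le C|a|$. Hence $b\to0$ and $b^\alpha\le C|a|$. For fixed $y$ it follows that $y^\alpha W(y/b)=q_0b^\alpha+o(|a|)$. Dividing (5.2) by $|a|$ gives
$$\limsup_{\tau\to\infty}\Big|\phi_\ell(y)-\frac{q_0b^\alpha}a\Big|\le Cy^2 .$$
Letting $y\to0$, we find
$$a>0,\qquad q_0b^\alpha\sim a.\tag{5.3}$$
Since $\alpha\le2$, (5.2) also gives
$$\tilde w(b\xi,\tau)\to W(\xi)\qquad\text{for every }\xi>0.\tag{5.4}$$
For $y\ge y_1$ we have $y^\alpha W(y/b)\ge ca$. So (5.2) provides $y_0>0$ such that
$$\phi_\ell>0\quad\text{and}\quad\tilde w(\cdot,\tau)>0\quad\text{on }[0,y_0],\text{ for all large }\tau.\tag{5.5}$$

**Step 3: the law of $a$.** Projecting (2.5) gives
$$a'+(\ell-\beta)a=-\|\phi_\ell\|^{-2}\langle U_ff,\phi_\ell\rangle .$$
By (5.1) and $|\tilde w|\le1+y$,
$$U_f|f|\le Ca^{3/2}y^{-2-\alpha/2}(1+y)^2e^{3y^2/32}.$$
Since $2+\alpha/2<n$, the right side of the equation for $a$ is $O(a^{3/2})$.

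If $(d,\ell)\neq(10,1)$, then $\ell>\beta$. So $a$ decays exponentially, and
$$a\sim a_\infty e^{-(\ell-\beta)\tau},\qquad a_\infty>0.\tag{5.6}$$

If $(d,\ell)=(10,1)$, then $\alpha=2$, $n=4$, $q_0=1$, $\phi_1=1-y^2/8$ and $\|\phi_1\|^2=4$. In this case
$$\langle U_ff,\phi_1\rangle=8\int_0^\infty\tilde w^3\phi_1\,y^3e^{-y^2/4}\,dy .$$
By (5.1), the part $y\ge1$ is $O(a^3)$. On $y\le1$ put $y=b\xi$. There $|\tilde w|\le C\min(1,\xi^{-2})$, by (5.1) and (5.3). So (5.4) and dominated convergence give
$$\langle U_ff,\phi_1\rangle\sim8b^4\int_0^\infty\frac{\xi^3\,d\xi}{(1+\xi^2)^3}=2b^4\sim2a^2 .$$
Thus $a'=-(\frac12+o(1))a^2$, and
$$a\sim2/\tau.\tag{5.7}$$

Put $\mu(t)=\sqrt{T-t}\;b(\tau)$. By (5.3), $\mu^2\sim(T-t)(a/q_0)^{2/\alpha}$. By (5.6) and (5.7), $\mu^2$ has the asymptotics claimed for $\lambda$.

**Step 4: uniform convergence.** Let $R=\xi_0\mu(t)/2$. Since $R^2=o(T-t)$, Step 3 shows that $\mu(t')/\mu(t)\to1$ uniformly for $t'\in[t-R^2,t]$. By the definition of $y_1$, we then have $w>\frac34$ on $[0,R]\times[t-R^2,t]$.

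Lemma 5.3 and (2.2) give $\mu(t)^2|u|\le C$ on $\mathbb R_+\times[t-R^2/2,t]$. By scaling and interior parabolic estimates, the functions $\xi\mapsto\mu^2u(\mu\xi,t)$ are equicontinuous on compact subsets of $[0,\infty)$. They converge pointwise to $Q$ on $(0,\infty)$ by (5.4). They are bounded by $2\xi^{-2}+B\mu\xi^{-1}$ by (2.2). Hence they converge to $Q$ uniformly on $[0,\infty)$. This gives $\lambda\sim\mu^2$ and (1.2).

**Step 5: the final profile.** For $R=e^{-\tau/2}$ and $-2\le t<0$, set
$$v^R(r,t)=\frac{v(Rr,T+R^2t)}{R^\alpha a(\tau)}.$$
This function solves $\partial_tv^R=\Delta_nv^R-ka^2r^{-2-2\alpha}(v^R)^3$. By Lemma 5.1 it is bounded by $Ce^{r^2/16}$. By (5.1), (5.6) and (5.7), it converges pointwise to the polynomial $(-t)^\ell\phi_\ell(r/\sqrt{-t})$. Interior estimates upgrade this to $C^1_{loc}$ convergence on $(0,\infty)\times(-2,0]$.

Evaluating at $(r,t)=(1,0)$ gives
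$$w(R,T)\sim\frac{(-1)^\ell}{4^\ell(n/2)_\ell}\,a(2|\log R|).$$
With (5.6) and (5.7), this is the claimed final profile. ∎

The index of the blowup is thus the order of $f$. We record one more consequence of Step 5. We have $F/a=\partial_tv^R(\cdot,-1)$, so (4.1), (5.1) and dominated convergence give
$$F/a\to-\ell\phi_{\ell-1}\quad\text{in }L^2_\rho .\tag{5.8}$$

## 6. Control of the inner region

**Proof of Lemma 5.1.** With respect to $s^{n-1}ds$, the kernel of $e^{t\Delta_n}$ is
$$\frac1{2t}(rs)^{1-n/2}I_{n/2-1}\Big(\frac{rs}{2t}\Big)e^{-(r^2+s^2)/4t}\le Ct^{-n/2}e^{-(r-s)^2/4t}.$$
Here we used $I_m(z)\le C_mz^me^z$. We also have the identity
$$\frac{s^2}4-\frac{(r-s)^2}2=\frac{r^2}2-\frac{(s-2r)^2}4 .$$
By the Cauchy–Schwarz inequality, therefore,
$$e^{t\Delta_n}|g|(r)\le Ce^{r^2/3}\big\|(1+y)^{-1}g\big\|\qquad(\tfrac12\le t\le1).\tag{6.1}$$

Take $\sigma\in[\tau-3,\tau-2]$ and apply (2.4) from the time $T-e^{-\sigma}$. After rescaling lengths by $e^{-\sigma/2}$, the elapsed time lies in $[\frac12,1]$, and the point $Ry$ becomes at most $y/e$. Since $3e^2>16$, (6.1) gives
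$$|v(Ry,t)|\le CR^\alpha e^{y^2/16}\|f(\sigma)\|,\qquad|v_t(Ry,t)|\le CR^{\alpha-2}e^{y^2/16}\big\|(1+y)^{-1}F(\sigma)\big\| .$$

Put $g=f-f_\infty$. Since $\frac y2\partial_yf_\infty=\beta f_\infty$, we have $F=f_\tau+\frac y2g_y-\beta g$. Testing (4.2) with $g$ gives $\frac12(\|g\|^2)'+\|g_y\|^2\le\beta\|g\|^2$. Hence
$$\int_{\tau-3}^{\tau-2}\big\|(1+y)^{-1}F\big\|^2d\sigma\le C\Big(E(f(\tau-3))-E(f(\tau-2))+\|g(\tau-3)\|^2\Big).$$
We let $\delta(\tau)$ be a suitable multiple of the square root of the right side, which tends to $0$. If $f_\infty=0$, Lemma 4.3 gives $0\le E\le C\|f\|^2$ and $\|f(\tau-3)\|\le C\|f(\tau)\|$. The remaining claims follow. ∎

**Proof of Lemma 5.2.** Put $W_b=W(\cdot/b)$ and $g=f-y^\alpha W_b$. Then
$$|\Delta_ng-Ug|\le\delta,\qquad U=ky^{-2}(\tilde w^2+\tilde wW_b+W_b^2)\ge0,\qquad g(0)=g(y_1)=0 .$$
Comparison with $\pm\delta(y_1^2-y^2)/2n$ gives $|g|\le\delta y_1^2/2n$ on $(0,y_1]$.

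Let $\eta>0$ be a small constant depending only on $d$. Let $y_2\le1$ be maximal such that $|\tilde w-W_b|\le\eta$ on $[y_1,y_2]$. By Lemma 2.2,
$$U\le Cy^{-2}\big(\eta^2+\min(1,y_1/y)\big)\quad\text{on }(0,y_2].$$
Let $m(y)=\sup_{(0,y]}|g|$. We integrate the equation for $g$ against $y^{n-1}$ from $0$ and use $n\ge4$. If $\eta$ is small enough, this gives
$$m'\le|g'|\le\frac{\delta y}n+\Big(\frac1y+\frac{Cy_1}{y^2}\Big)m\quad\text{a.e. on }[y_1,y_2].$$
Hence $(m\,y^{-1}e^{Cy_1/y})'\le\delta e^C$, and so $m(y)\le C\delta y^2$ on $[y_1,y_2]$.

It follows that $|\tilde w-W_b|\le C\delta y^{2-\alpha}\le C\delta$ on $[y_1,y_2]$. If $C\delta_0<\eta$, this forces $y_2=1$. ∎

## 7. The existence of all blowup speeds

We first give a criterion for a trajectory of $S$ to come from a solution that stays smooth until the expected time.

**Lemma 7.1.** *Let $\phi_\ell>0$ on $[0,y_0]$. There is $\delta_1=\delta_1(\ell,y_0)\in(0,1)$ with the following property. Let $u$ be smooth at a time $t_0<T(u_0)$, let $R>0$, and let $f_0=y^\alpha w(Ry,t_0)\in K$. Assume that*

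- *$S(\tau)f_0$ tends to $0$ with order at least $\ell$;*
- *$N(f_0)\le\ell-\beta+\delta_1$;*
- *$w(\cdot,t_0)>0$ on $[0,Ry_0]$.*

*Then $T(u_0)=t_0+R^2$ and $u_0\in\Sigma_\ell$.*

*Proof.* Let $f(\tau)=S(\tau)f_0$ and $T=t_0+R^2$. The frequency stays in $[\ell-\beta,\ell-\beta+\delta_1]$, so the order is exactly $\ell$.

If $\delta_1$ is small, then $f(y_0,\tau)\ne0$ for all $\tau\ge0$. Otherwise Lemma 4.4, applied to time translates of counterexamples with $\delta_1\to0$, would give $\phi_\ell(y_0)=0$. By continuity, $f(y_0,\tau)>0$.

Suppose $t_1=T(u_0)<T$. By (4.3), $w\ge c>0$ on the bottom and the side of the region
$$\{r\le y_0\sqrt{T-t},\ t_0\le t<t_1\}.$$
On the bottom we also have $w\ge1-Cr^2$. Now $1-W(\xi)\ge c'\min(\xi^2,1)$ and $W(\infty)=0$. Hence, for small $\mu$, we have $W(r/\mu)\le w$ on the bottom and the side. By comparison in (2.3), the same holds in the whole region. So $u\ge\mu^{-2}Q(r/\mu)$ is bounded below there, which contradicts blowup at $t_1$.

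If $T(u_0)>T$, then (4.3) gives $f(\tau)\to y^\alpha$, again a contradiction. ∎

**Proof of Theorem 1.2.** For $c\in\mathbb R^\ell$ let $\varphi_c=\phi_\ell+\sum_{j<\ell}c_j\phi_j$. Fix $\varrho,y_0>0$ such that $\varphi_c\ge\frac12$ on $[0,y_0]$ for $|c|\le\varrho$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\epsilon>0$ put $L=|\log\epsilon|$, $b=L\epsilon^{1/\alpha}$, and
$$\vartheta=\chi(y/b)+1-\chi(y/L),\qquad w_c=\vartheta+(1-\vartheta)\,\epsilon y^{-\alpha}\varphi_c,\qquad f_c=y^\alpha w_c .$$
Then $u_c=(w_c-1)/r^2\in C_0^\infty(\mathbb R_+)$. For small $\epsilon$ we have $|w_c|\le1$, and $w_c>0$ on $[0,y_0]$. Moreover,
$$\|f_c/\epsilon-\varphi_c\|^2_{H^1_\rho}\le CL^{2\alpha}b^{n-2}+C\epsilon^{-2}e^{-L^2/5}\to0 .$$
Since $w_c\to0$ pointwise, Hardy's inequality and dominated convergence give $P(f_c)/\epsilon^2\to0$. Therefore, uniformly for $|c|\le\varrho$,
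$$N(f_c)\to\frac{\langle(A-\beta)\varphi_c,\varphi_c\rangle}{\|\varphi_c\|^2}\le\ell-\beta,$$
with equality only if $c=0$. Fix $\epsilon$ so small that

- $N(f_c)\le\ell-\beta+\delta_1$ for $|c|\le\varrho$, and $N(f_c)<\ell-\beta$ for $|c|=\varrho$;
- $\|f_c\|<\|y^\alpha\|$;
- the map $c\mapsto\Pi f_c$ has nonzero degree at $0$ on the ball $|c|\le\varrho$.

The last condition can be met because $\epsilon^{-1}\Pi f_c$ tends uniformly to $\sum_{j<\ell} c_j\phi_j$.

Suppose $\Pi S(\sigma)f_c=0$. Then $2E\ge(\ell-\beta)\|S(\sigma)f_c\|^2\ge0$ at time $\sigma$. By Lemma 4.3, $N\ge\ell-\beta$ on $[0,\sigma]$. Hence $|c|<\varrho$, and
$$\|S(\tau)f_c\|\le e^{-(\ell-\beta)\tau}\|f_c\|\qquad(0\le\tau\le\sigma).\tag{7.1}$$
By homotopy invariance of the degree, for every $\sigma$ there is $c_\sigma$ with $\Pi S(\sigma)f_{c_\sigma}=0$.

Let $c$ be a limit point of $c_\sigma$ as $\sigma\to\infty$. Then (7.1) holds for all $\tau$. By Lemma 4.2 and (4.6), $S(\tau)f_c$ tends to $0$ with order at least $\ell$. Lemma 7.1, with $t_0=0$ and $R=1$, gives $u_c\in\Sigma_\ell$. ∎

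## 8. Stability and genericity

We prove Theorem 1.3. Let $u^*\in\Sigma_\ell$ and $T^*=T(u^*)$. Take $y_0$ from (5.5) and $\delta_1$ from Lemma 7.1.

**Step 1: parameters.** For small $R$ put $t_0=T^*-R^2$ and
$$\Psi(u_0,\theta)=y^\alpha w_{u_0}(Ry,t_0+\theta),\qquad f^*(\tau)=S(\tau)\Psi(u^*,0).$$
Here $w_{u_0}$ is the solution of (2.1) arising from $u_0$. Near $(u^*,0)$, the map $\Psi$ is $C^1$ into $H^1_\rho$, and by (2.2) it takes values in $K$. By (5.6) and (5.7), $\|f^*(\sigma)\|\le C/(|\log R|+\sigma)$.

We can therefore fix $R$ so that, for $(u_0,\theta)$ near $(u^*,0)$, the last two hypotheses of Lemma 7.1 hold at time $t_0+\theta$, and
$$\|\Psi\|^2+2\sup_{\sigma\ge0}\sigma\|f^*(\sigma)\|^2<\epsilon_\ell^2 .\tag{8.1}$$
The derivative $\partial_\theta\Psi(u^*,0)$ equals $R^{-2}F(\cdot,2|\log R|)$. By (5.8) we may also assume that $\gamma\,\partial_\theta\Psi(u^*,0)$ is within $1/(10\ell)$ of $\hat\phi_{\ell-1}$ in $L^2_\rho$, for some real $\gamma\ne0$.

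The linearization of (1.1) along $u^*$ has the form $z_t=\Delta z+cz$ on $\mathbb R^{d+2}\times[0,t_0]$, with $c$ bounded. An $L^2$ solution of such an equation that vanishes at the final time vanishes identically [LM]. Applied to the adjoint equation, this shows that the linearized flow has dense range in $L^2_{rad}(\mathbb R^{d+2})$.

The map $z\mapsto y^{\alpha+2}z(Ry)$ from $L^2_{rad}(\mathbb R^{d+2})$ to $L^2_\rho$ is bounded with dense range. So there are smooth compactly supported $\zeta_0,\dots,\zeta_{\ell-2}$ such that $\partial_{u_0}\Psi(u^*,0)\zeta_j$ is within $1/(10\ell)$ of $\hat\phi_j$. They are linearly independent. Let $Y$ be a closed complement of their span in $X$. For $z\in Y$ and $p\in\mathbb R^\ell$, put
$$u_0=u^*+z+\sum_{j\le\ell-2}p_j\zeta_j,\qquad\theta=\gamma p_{\ell-1},\qquad\iota p=\sum_{j<\ell}p_j\hat\phi_j .$$
We now regard $\Psi$ as a function of $(z,p)$. There are $\varrho>0$ and $C_1\ge1$ such that, when all arguments have norm at most $\varrho$,
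$$\|\Psi(z,p)-\Psi(z',p')-\iota(p-p')\|\le\tfrac15|p-p'|+C_1\|z-z'\|_X .\tag{8.2}$$
For $g=\Psi(z,p)-\Psi(z',p')$, it follows that
$$\|g_+\|\le\|g_-\|\quad\Longrightarrow\quad|p-p'|\le4C_1\|z-z'\|_X.\tag{8.3}$$

**Step 2: construction of the graph.** Fix $z$ with $\|z\|_X<\varrho/(8C_1)$. Put $f(\tau)=S(\tau)\Psi(z,p)$, $g=f-f^*$ and $\Phi_\sigma(z,p)=\Pi g(\sigma)$.

Suppose $\Phi_\sigma(z,p)=0$. For $\tau\le\sigma$,
$$E(f(\tau))\ge E(f(\sigma))\ge-\tfrac12\|\Pi f(\sigma)\|^2\ge-\tfrac12\|f^*(\sigma)\|^2 .$$
Since $(\|f\|^2)'\le-4E$, (8.1) gives $\|f\|\le\epsilon_\ell$ on $[0,\sigma]$. Lemma 4.5(a) then gives $\|g_+\|\le\|g_-\|$ on $[0,\sigma]$. By (8.3), $|p|\le\varrho/2$.

Thus $\Phi_\sigma(z,\cdot)$ never vanishes on $|p|=\varrho$. By (8.2) it has the same degree as $\iota$ when $\sigma=0$. So it has a zero $p_\sigma$ for every $\sigma$.

Let $p$ be a limit point of $p_\sigma$ as $\sigma\to\infty$. The corresponding trajectory satisfies $\|f\|\le\epsilon_\ell$ and $\|g_+\|\le\|g_-\|$ for all $\tau$. It therefore tends to $0$. If its order were $\ell'<\ell$, then (4.6) would give $\|f^*\|/\|f\|\to0$ and $g/\|g\|\to\pm\hat\phi_{\ell'}$. This contradicts $\|g_+\|\le\|g_-\|$. So the order is at least $\ell$.

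By Lemma 4.5(b) and (8.3), $p=p(z)$ is the only parameter in $|p|\le\varrho$ for which the order is at least $\ell$, and $z\mapsto p(z)$ is Lipschitz. By Lemma 7.1, the corresponding $u_0$ lies in $\Sigma_\ell$ and $T(u_0)=T^*+\theta$.

Conversely, let $u_0\in\Sigma_\ell$ be near $u^*$, with $T(u_0)$ near $T^*$. Then $\Psi(u_0,T(u_0)-T^*)$ has order $\ell$, so its parameters satisfy $p=p(z)$. For suitable $\mathcal O$ and $\theta_0$, therefore, $\mathcal M$ is the graph of $(p_0,\dots,p_{\ell-2})$ over an open subset of $Y$. On this graph $T=T^*+\gamma p_{\ell-1}(z)$.

**Step 3: the graph is $C^1$.** Fix $z_0$ and $\sigma$. The solution with parameters $(z_0,p(z_0))$ is smooth until time $T^*+\theta$. By (4.3), $\Phi_\sigma$ is $C^1$ near this point.

Nearby trajectories have norm less than $\epsilon_\ell$ on $[0,\sigma]$. So Lemma 4.5(a) and (8.2) give, for $p,p'$ near $p(z_0)$,
$$\|\Phi_\sigma(z_0,p)-\Phi_\sigma(z_0,p')\|\ge\tfrac12e^{-\nu\sigma}|p-p'| .$$
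Hence $\|(\partial_p\Phi_\sigma)^{-1}\|\le2e^{\nu\sigma}$ at $(z_0,p(z_0))$. On the other hand, Lemma 4.5(b) gives
$$\|\Phi_\sigma(z,p(z))-\Phi_\sigma(z',p(z'))\|\le Ce^{-(\nu+1/4)\sigma}\|z-z'\|_X .$$
With $L_\sigma=-(\partial_p\Phi_\sigma)^{-1}\partial_z\Phi_\sigma$, we obtain
$$\limsup_{z,z'\to z_0}\frac{|p(z)-p(z')-L_\sigma(z-z')|}{\|z-z'\|_X}\le Ce^{-\sigma/4}.$$
So $L_\sigma$ converges in norm as $\sigma\to\infty$, and $p$ is strictly differentiable at $z_0$. A map that is strictly differentiable at every point of an open set is $C^1$. This proves (i).

**Step 4: genericity.** For $\ell=1$, part (i) says that $\Sigma_1$ is open. Now let $u^*\in\Sigma_\ell$ with $\ell\ge2$. The set
$$\mathcal U=\{u_0\in X:\ \operatorname{ess\,inf}\,(1+r)(u^*-u_0)>0\}$$
is open and has $u^*$ in its closure. Since $\mathcal M$ has empty interior, we can choose $u_0\in\mathcal U\setminus\mathcal M$ arbitrarily close to $u^*$.

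By comparison and Lemma 2.1, $T(u_0)\le T^*$. By lower semicontinuity, $T(u_0)$ is close to $T^*$. Hence $N(\Psi(u_0,T(u_0)-T^*))<\ell+1-\beta$, and $u_0$ has index at most $\ell$. Since $u_0\notin\mathcal M$, its index is less than $\ell$.

By induction on $\ell$, $u^*\in\overline{\Sigma_1}$. So $\Sigma\setminus\Sigma_1$ lies in the boundary of the open set $\Sigma_1$, and is nowhere dense. ∎

## 9. Lower dimensions

We prove Theorem 1.4 along the lines of [MM], using two known results.

**Zero numbers** [An, CP]. Let $z$ be a smooth radial solution of $z_t=\Delta z+cz$ on $\{r\le R\}\times[t_1,t_2]$, with $c$ bounded and $z(R,t)\ne0$. The number of zeros of $z(\cdot,t)$ in $[0,R]$ is finite for $t>t_1$ and nonincreasing. It drops whenever $z(0,t)=0$. Finiteness and monotonicity also hold for one-dimensional linear parabolic equations with smooth coefficients, on an interval at whose ends $z$ does not vanish.

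**Backward uniqueness** [ESS]. Let $z$ be smooth and of polynomial growth on $\{r\ge r_0\}\times[t_1,T]$, with $|z_t-\Delta z|\le C(|z|+|\nabla z|)$. If $z(\cdot,T)=0$, then $z\equiv0$.

Let $5\le d\le9$ and $T=T(u_0)<\infty$. By (2.2), backward uniqueness applies to $w$ and to $u_t$ for every $r_0>0$. Neither function vanishes identically, because $w(0,t)=1$ and $u$ blows up. So there are $R,R'>0$ with $w(R,T)\ne0$ and $u_t(R',T)\ne0$.

The zero number results then give two facts for $t$ near $T$. The number of zeros of $w(\cdot,t)$ in $[0,R]$ is at most some constant $Z$. Also, $u(0,t)$ is monotone.

Suppose the blowup is of type II. For large $j$, let $t_j$ be the first time at which $\|u\|_{L^\infty}=2^j$. If $2^j(t_{j+1}-t_j)$ were bounded, we would have $T-t_j\le C2^{-j}$, and the blowup would be of type I. So $2^j(t_{j+1}-t_j)\to\infty$ along a subsequence.

Along a further subsequence, $2^{-j}u(2^{-j/2}r,t_j+2^{-j}t)$ converges locally smoothly to a solution $u_\infty$ defined for all $t\in\mathbb R$. By (2.2), we have $-2\min(1,r^{-2})\le u_\infty\le0$ and $\|u_\infty(\cdot,0)\|_{L^\infty}=1$.

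The function $u_\infty(0,t)$ is monotone. By the strong maximum principle, it is negative for $t>0$. So at least one of its limits at $\pm\infty$ is a number $-c_0<0$. A limit of time translates of $u_\infty$ is then a solution $\bar u$ with $\bar u(0,t)\equiv-c_0$.

If $\bar u_t$ were nonzero at some point, its zero number on a suitable ball would drop at every time in an interval, which is impossible. So $\bar u$ is stationary, and $1+r^2\bar u=W(\sqrt{c_0}\,r)$. As a limit of rescalings of $w$, this function has at most $Z$ sign changes. This contradicts Lemma 2.2. ∎

## 10. The ground state

For $d\ge10$, Lemma 2.2 is contained in [BDG]. We include a short proof of the whole statement.

The regular solution $Q$ exists near $0$, and $W=1-\xi^2+O(\xi^4)$. In the variable $\log\xi$,
$$\ddot W+(d-4)\dot W+k(W-W^3)=0 .$$
The energy $\frac12\dot W^2+k(\frac12W^2-\frac14W^4)$ decreases strictly from $k/4$. So $|W|<1$, the solution is global, and it converges to the equilibrium $0$.

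The roots of $z^2+(d-4)z+k$ have negative real parts. Hence $W=O(\xi^{-\epsilon})$ for some $\epsilon\in(0,1)$. For $5\le d\le9$ the roots are not real, so $W$ changes sign infinitely often.

Let $d\ge10$. The functions $V=\xi^\alpha W$ and $Z=-\xi^{\alpha+1}W'$ solve
$$(\xi^{n-1}V')'=k\xi^{n-3}W^2V,\qquad(\xi^{n-1}Z')'=3k\xi^{n-3}W^2Z .$$
Both are positive and increasing near $0$, and the equations keep them so. Integrating the first equation gives $V'\le C\xi^{-1-\epsilon}V$ for $\xi\ge1$. Thus $V$ is bounded and increases to some $q_0>0$. The formula for $d=10$ is checked by substitution. ∎

## 11. Maximum principle

**Proof of Lemma 2.1.** Nonnegative constants are supersolutions of (1.1), so $u\le B$. The function $\bar w=1+Br$ is nondecreasing and satisfies
$$\bar w_{rr}+\frac{d-3}r\bar w_r+\frac k{r^2}(\bar w-\bar w^3)\le\frac{(d-3)B}r-\frac{2kB}r\le0 .$$
We have $\pm w\le\bar w$ at $t=t_1$ and at $r=0$. The function $w-w^3$ is decreasing for $w\ge1$, and $w$ grows at most linearly in $r$. The maximum principle gives $\pm w\le\bar w$. The bound on $|u|$ follows from $u=(w-1)/r^2$. ∎

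**Proof of Lemma 5.3.** By scaling, take $R=1$ and $t_0=0$. The function $z=-u$ solves $z_t=\Delta z+3kz^2-kr^2z^3$ in $\mathbb R^{k+4}$. Put
$$D=(1-t/2)r^2+t/2,\qquad\bar z=\frac1{4D}.$$
For $0\le r,t\le1$,
$$4D^2\big(\bar z_t-\Delta\bar z-3k\bar z^2\big)=-D_t+\Delta D-\frac{2|\nabla D|^2}D-\frac{3k}4\ge-\frac12+2k\Big(1-\frac t2\Big)-\frac{3k}4>0 .$$
So $\bar z$ is a supersolution. On $\{t=0\}$ and $\{r=1\}$ we have $D=r^2$, and the hypothesis says that $z\le\bar z$ there. Hence $z\le\bar z\le\frac12(r^2+t)^{-1}$. ∎

**Remark 11.1 (No growth condition is needed).** Let $u$ be any smooth radial solution on $\mathbb R^{d+2}\times(0,T)$. Fix $t_1>0$ and $r_0\ge2$. On $\{|r-r_0|<1,\ t>t_1\}$ consider $Mr_0\zeta$, where
$$\zeta=(t-t_1)^{-1/2}+\big(1-(r-r_0)^2\big)^{-1}.$$
For this function, the linear terms in (2.1) are $O(Mr_0\zeta^3)$, while the absorbing term is at least $cM^3r_0\zeta^3$. So for large $M=M(d)$ it is a supersolution, and it is infinite on the parabolic boundary. Therefore $|w(r_0,t)|\le Mr_0\big(1+(t-t_1)^{-1/2}\big)$.

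Thus $u(t)\in X$, locally uniformly in $t\in(0,T)$. Theorems 1.1 and 1.4 consequently apply to every smooth solution that cannot be continued past a finite time $T$.
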